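\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Div}{\mathbf{D}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tree}{\mathscr{T}}
\newcommand{\ave}[1]{\langle #1\rangle}

\swapnumbers\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title[UMD-valued Fourier series beyond $L\log L$]{Pointwise convergence of UMD-valued Fourier series in and beyond $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
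We prove that the Fourier series of every function in $L\log L(\T;X)$ converges almost everywhere, for every UMD space $X$. The same holds in the larger class $L\log L/(\log\log L)^{\gamma}$, where $\gamma>0$ depends only on the martingale cotype of $X$. This extends the convergence theorems in $L^p$, $p>1$, of Hyt\"onen and Lacey for intermediate UMD spaces and of Di Plinio for general UMD spaces. The proof uses entropy to count the jumps of modulated martingales.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the integrability needed in Carleson's theorem \cite{Car} when the functions take values in a complex Banach space $X$. Hyt\"onen and Lacey \cite{HL} proved almost everywhere convergence in $L^p$, $1<p<\infty$, when $X$ is a complex interpolation space between a UMD space and a Hilbert space. Di Plinio \cite{DP} recently extended this to all UMD spaces. We show that, in this generality, convergence persists in $L\log L$ and somewhat beyond.

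Write $e(x)=e^{2\pi ix}$ and $e_\xi(y)=e(\xi y)$. The partial Fourier integrals and their maximal function are
\[
 S_{m,n}f(x):=\int_\R f(y)\frac{e(n(x-y))-e(m(x-y))}{2\pi i(x-y)}\ud y,\qquad S^*f:=\sup_{m<n}|S_{m,n}f|.
\]
Every UMD space has martingale cotype $q$ for some $q\in[2,\infty)$, that is, $\sum_k\E|d_k|^q\lesssim\E|\sum_kd_k|^q$ for martingale differences \cite{Pis,HNVW}. We fix such a $q$ and put
\[
 \beta:=\frac1{500(q+5)},\qquad \psi_\gamma(u):=\frac{\log(e^e+u)}{(\log\log(e^e+u))^{\gamma}}.
\]

\begin{theorem}\label{thm:main}
Let $X$ be a UMD space and $0\le\gamma<\beta$. Let $f:\R\to X$ be such that $f(x)/(1+|x|)$ is integrable and $|f|\psi_\gamma(|f|)$ is locally integrable. Then
\[
 S_{m,n}f(x)\to f(x)
\]
as $m\to-\infty$, $n\to\infty$, for a.e.\ $x\in\R$. Moreover, all $g\in L^1(\R;X)\cap L^\infty(\R;X)$ and $\lambda>0$ satisfy
\begin{equation}\label{eq:max}
 \big|\big\{S^*g>\lambda\,\psi_\beta(\|g\|_\infty/\lambda)\big\}\big|\le C_X\frac{\|g\|_1}{\lambda}.
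\end{equation}
\end{theorem}

The hypotheses hold for every $f\in L^p(\R;X)$, $1<p<\infty$, so UMD is necessary by \cite[Proposition 2.1]{HL}. The periodic version is Theorem~\ref{thm:T}.

For scalar functions, Hunt \cite{Hunt} showed that $|\{S^*1_F>\lambda\}|\lesssim\lambda^{-1}\log(1/\lambda)|F|$ for small $\lambda$, and Antonov \cite{Ant} derived convergence in $L\log L\log\log\log L$. Convergence in $L\log L$ is the result of a recent preprint of OpenAI \cite{OAI}. The vector-valued theory began with Rubio de Francia's theorem for UMD lattices \cite{RdF}. Besides \cite{HL,DP}, it includes variational estimates in intermediate spaces \cite{AU} and, for Walsh series, in all UMD spaces \cite{CJOW}. The result closest to ours is \cite[Proposition 3.2]{DP}, which gives Hunt's bound for UMD-valued model sums. Estimate \eqref{eq:max} improves on that bound by a power of $\log\log(1/\lambda)$, and this gain takes us past $L\log L$.

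The proof has three parts. The maximal operator is controlled by the number of jumps of the dyadic martingales of $fe_\xi$, uniformly in $\xi$; here, and only here, we use Di Plinio's packing theorem for single tiles. Martingale cotype then reduces the counting of jumps to positive scalar functions. The main part shows that a positive function of height $e^K$ has only $o(K)$ jumps. For this we add to the frequency an independent random \emph{mask}, which hides the frequency while revealing little about a point sampled from $f$.

We do not use the theorem of \cite{OAI}, but several devices below appear there: averaged dyadic shifts, signed sums of frequencies, noisy sums, and labels of the input point whose cost is measured by information. Comparing an entropy optimizer with competitors is the method of \cite{GGMT}. Other sources are credited where they are used.

The optimal class is not determined here. Konyagin \cite{Kon} showed that scalar Fourier series can diverge when $\psi_\gamma(u)$ is replaced by $o(\sqrt{\log u/\log\log u})$. We have not been able to decide whether $\psi_\gamma(u)$ can be replaced by $(\log u)^{1-\varepsilon}$ with $\varepsilon=\varepsilon(X)>0$. Our gain is limited by the pigeonhole argument in \eqref{eq:pigeon}, and $\beta$ has not been optimized.

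Section~\ref{sec:around} derives the convergence statements from \eqref{eq:max}. Section~\ref{sec:trees} states the jump estimates, and Sections~\ref{sec:entropy} and~\ref{sec:duality} supply the tools for them. They are proved in Sections~\ref{sec:steps}--\ref{sec:vector}, and \eqref{eq:max} follows in Section~\ref{sec:final}.

\section{Consequences of the maximal estimate}\label{sec:around}

Assume \eqref{eq:max}, and let $E$ be an interval of length one. Since $\psi_\beta$ is increasing,
\begin{equation}\label{eq:local}
 \|S^*g\|_{L^{1,\infty}(E)}\lesssim\alpha\,\psi_\beta(\|g\|_\infty/\alpha)\qquad\text{whenever }\alpha\ge\|g\|_1.
\end{equation}
Suppose that $\int|f|\psi_\gamma(|f|)<\infty$. Let $f_0$ be the part of $f$ where $|f|\le e$, and $f_j$ the part where $2^{j-1}<\log|f|\le2^j$. Using \eqref{eq:local} with $\alpha=\|f_j\|_1+4^{-j}$, we get
\begin{equation}\label{eq:layers}
 \sum_{j\ge0}\log(2+j)\|S^*f_j\|_{L^{1,\infty}(E)}\lesssim1+\int|f|\psi_\gamma(|f|).
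\end{equation}
Recall that $\|\sum_jg_j\|_{L^{1,\infty}}\lesssim\sum_j\log(2+j)\|g_j\|_{L^{1,\infty}}$ \cite{Kal}. Hence $S^*(\sum_{j>k}f_j)\to0$ in $L^{1,\infty}(E)$. The function $\sum_{j\le k}f_j$ is an $L^1$ limit of uniformly bounded test functions, and \eqref{eq:local} controls the error. It follows that $S_{m,n}f\to f$ a.e.\ on $E$. For $f$ as in Theorem~\ref{thm:main}, we apply this to $f1_{3E}$, and the Riemann--Lebesgue lemma to the rest.

\begin{theorem}\label{thm:T}
Let $X$ be a UMD space, $0\le\gamma<\beta$, and $\int_\T|f|\psi_\gamma(|f|)<\infty$. Then $s_{m,n}f:=\sum_{k=m}^n\hat f(k)e_k\to f$ almost everywhere as $m\to-\infty$, $n\to\infty$, and
\[
 \Big\|\sup_{m<n}|s_{m,n}f|\Big\|_{L^{1,\infty}(\T)}\lesssim1+\int_\T|f|\psi_\gamma(|f|).
\]
\end{theorem}

\begin{proof}
The function $1/\sin\pi u-1/(\pi u)$ is bounded for $|u|\le\frac12$. Thus $s_{m,n}f-S_{m-1/2,n+1/2}(f1_{[-1,2)})$ is $O(\|f\|_1)$ on $[0,1)$, and it tends to zero by the Riemann--Lebesgue lemma. Now use \eqref{eq:layers} and the convergence just proved.
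\end{proof}

\section{Trees and jumps}\label{sec:trees}

From now on $K$ is large and $L:=\log K$. A \emph{tree} $\tree$ is a finite collection of dyadic subintervals of a root interval, which contains the root, and the parent and sibling of each of its other elements. The elements are called nodes, and the minimal ones leaves. We rescale the root to $[0,1)$ and view it as a probability space. The \emph{chain} of $x$ is the decreasing sequence of nodes that contain $x$.

A pair $(f,\tree)$ has \emph{height} $K$ if $f$ is supported in the root, $|f|\le e^K$, and the averages satisfy $\ave{|f|}_I\le1$ for all $I\in\tree$. We write $\hat f_I(\xi):=\ave{fe_\xi}_I$, and use the same sign for Fourier transforms of measures.

The number of \emph{$\delta$-jumps} of a sequence $(z_k)$ is the largest $r$ for which there are $k_1<l_1\le k_2<l_2\le\dots\le k_r<l_r$ with $|z_{l_i}-z_{k_i}|>\delta$. Cutting a sequence at one of its terms destroys at most one jump. Let $\cJ_\delta f(x)$ be the supremum over $\xi\in\R$ of the number of $\delta$-jumps of $\hat f_I(\xi)$ along the chain of $x$. Our two estimates for this quantity are the following.

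\begin{proposition}\label{prop:scalar}
If $0\le\rho\le e^K$ and $\ave{\rho}_I=1$ for all $I\in\tree$, then $\|\cJ_\delta\rho\|_2\lesssim\delta K$ for $\delta=L^{-1/500}$.
\end{proposition}

\begin{proposition}\label{prop:vector}
If $X$ has martingale cotype $q$, and $(f,\tree)$ is an $X$-valued pair of height $K$, then $\|\cJ_\delta f\|_2\lesssim\delta K$ for $\delta=L^{-\beta}$.
\end{proposition}

In both cases it is enough to bound the median.

\begin{lemma}\label{lem:restart}
Consider a class of pairs $(f,\tree)$ that is closed under restriction to a node. If $A\ge1$ and $|\{\cJ_\delta f>A\}|\le\frac12$ throughout the class, then $\|\cJ_\delta f\|_2\lesssim A$.
\end{lemma}

\begin{proof}
Stop at the maximal nodes where some frequency has made more than $A$ jumps. They cover at most half of the root. Start afresh in each of them. The points lying in at least $r$ stopping nodes have measure at most $2^{-r}$, and all other points satisfy $\cJ_\delta f\le r(A+2)$.
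\end{proof}

\section{The entropy of a mask: generalities}\label{sec:entropy}

We write $\Ent$, $\Div$ and $\Inf$ for entropy, relative entropy and mutual information \cite{CT}, and let a random variable stand for its law. Sums of random variables are independent sums unless a joint law is specified. We also use $\Ent(\sigma)=-\operatorname{tr}\sigma\log\sigma$ and $\Div(\sigma\|\sigma')=\operatorname{tr}\sigma(\log\sigma-\log\sigma')$ for \emph{states}, that is, positive operators of trace one. We need the following standard facts \cite{OP}:
\begin{itemize}
\item $\Div$ does not increase under channels (completely positive trace-preserving maps), which include measurements and random preparations of states;
\item $\|\sigma-\sigma'\|_1^2\le2\Div(\sigma\|\sigma')$ (Pinsker);
\item in dimension $n$, $|\Ent(\sigma)-\Ent(\sigma')|\le\|\sigma-\sigma'\|_1\log n+1$ (Fannes).
\end{itemize}

Let $\mu$ be a probability measure on $\R$ or on a finite abelian group, and let $W$ be a random element of the dual group, with law $\omega$. The pairing defines unit vectors $e_y\in L^2(\omega)$ and $e_w\in L^2(\mu)$. The states
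\[
 \sigma(\mu,W):=\int e_y\otimes\bar e_y\ud\mu(y)\ \text{ on }L^2(\omega),\qquad \int e_w\otimes\bar e_w\ud\omega(w)\ \text{ on }L^2(\mu)
\]
have the same nonzero eigenvalues. Their common entropy is denoted by $\cS(\mu,W)$. It will be finite wherever it is used. A \emph{label} is a finitely valued random variable $a$, produced from $y\sim\mu$ by a Markov kernel, and $\mu_a$ is the law of $y$ given $a$.

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item For every label $a$,
\[
 0\le\cS(\mu,W)-\E\,\cS(\mu_a,W)=\E\,\Div\big(\sigma(\mu_a,W)\|\sigma(\mu,W)\big)\le\Inf(a;y).
\]
The same holds with the roles of the two arguments exchanged.
\item $0\le\cS(\mu,W+N)-\cS(\mu,W)\le\min\{\cS(\mu,N),\Inf(N;N+W)\}$.
\item If $W_1,W_2$ are arbitrarily coupled copies of $W$, then
\[
 \E|\hat\mu-\hat\mu'|(W_1-W_2)\le\|\sigma(\mu,W)-\sigma(\mu',W)\|_1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The equality is the definition of $\Div$, and $\mu\mapsto\sigma(\mu,W)$ is a channel.

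(2) The difference is the mean relative entropy, with respect to their average over $n\sim N$, of the states of $W+n$ on $L^2(\mu)$. These are the images of $e_n\otimes\bar e_n$ under one channel, random multiplication by $e_W$. They are also the images of the laws of $W+n$ under another.

(3) If $|c|\le1$, the form $(u,v)\mapsto\E\,c(W_1,W_2)u(W_1)\overline{v(W_2)}$ defines a contraction of $L^2(\omega)$. Its trace against $\sigma(\mu,W)$ is $\E\,c(W_1,W_2)\hat\mu(W_1-W_2)$.
\end{proof}

We next compare $\mu$ with Lebesgue measure. For an interval $I$ with centre $c_I$, let $\lambda_I$ be the probability density $(2|I|)^{-1}\exp(-|y-c_I|/|I|)$. Let $\theta_I$ be a random frequency whose density is the squared modulus of the Fourier transform of $\lambda_I^{1/2}$. Put
\[
 \Delta_I(\mu,W):=\cS(\lambda_I,W)-\cS(\mu,W).
\]

\begin{lemma}[Uncertainty lemma]\label{lem:unc}
Let $\mu$ be supported in $I$, and let $W,N$ be real and finitely valued.
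\begin{enumerate}
\item $\Delta_I(\mu,W)\le\Div(\mu\,\|\,1_I\ud y/|I|)+C$.
\item For each finite partition of $I$ into dyadic subintervals $J$, there are $q_J>0$, independent of $\mu$ and $W$, such that $\sum_J\frac{|J|}{|I|}\log\frac{|J|}{|I|q_J}\le C$ and
\[
 \Delta_I(\mu,W)\le\sum_J\mu(J)\Big[\Delta_J(\mu(\cdot|J),W)+\log\frac{\mu(J)}{q_J}\Big]+C.
\]
\item $\cS(\lambda_I,W+N)-\cS(\lambda_I,W)\ge\Inf(N;N+W+\theta_I)$.
\item $\cS(\mu,\theta_I)\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c(y):=-\langle\log\sigma(\lambda_I,W)\,e_y,e_y\rangle$. Translation by $u$ changes $\lambda_I$ by a factor of at most $e^{|u|/|I|}$, and it conjugates the state by multiplication with $e_u$. As the logarithm is operator monotone, $|c(y+u)-c(y)|\le|u|/|I|$. Since $\int c\,\lambda_I=\cS(\lambda_I,W)$, it follows that
\begin{equation}\label{eq:DeltaD}
 \big|\Delta_I(\mu,W)-\Div\big(\sigma(\mu,W)\|\sigma(\lambda_I,W)\big)\big|\le2.
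\end{equation}
Monotonicity of $\Div$ now gives (1).

For (2) we use weights modelled on those of Jones \cite{Jones}. We may assume that the partition is nontrivial, and we order it by decreasing length. Put $P_J(y):=\exp(-|y-c_J|/(6|J|))$, $U_J:=1+\sum_{J'\preceq J}P_{J'}$ and $u_J:=U_J(c_J)$. Then $U_J\le u_J/P_J$, so that
\[
 \sum_Ju_J^{-2}P_J^3\le\sum_JP_JU_J^{-2}\le1
\]
by telescoping. Also $2|J|\lambda_J=P_J^6$ and $P_J^3\le4|I|\lambda_I$. Thus $\sum_Jq_J\lambda_J\le\lambda_I$ for $q_J:=|J|/(2|I|u_J^2)$. Moreover $\sum_J|J|u_J\lesssim|I|+\sum_J\int P_J\lesssim|I|$, which gives the first claim. By operator monotonicity of the logarithm, replacing $\lambda_I$ by $\sum q_J\lambda_J$ increases the relative entropy in \eqref{eq:DeltaD}. The second claim then follows from monotonicity under the channel that forgets $J$.

For (3), multiply by $\lambda_I^{1/2}$, take the Fourier transform and measure the frequency. Applied to $e_w\in L^2(\lambda_I)$, this measurement has outcome $w+\theta_I$, so monotonicity applies again.

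For (4), let $I=[-\frac12,\frac12)$. The state $\sigma(\mu,\theta_I)$ is unitarily equivalent to a mixture $\sigma$ of translates of $\lambda_I^{1/2}\in L^2(\R)$ by at most $\frac12$. With $A=y^2-\partial_y^2$, we get $\Ent(\sigma)\le\operatorname{tr}\sigma A+\log\operatorname{tr}e^{-A}\le C$.
\end{proof}

The next lemma explains the purpose of a mask.

\begin{lemma}[Masking lemma]\label{lem:mask}
Let $(\mu_l)_{l=0}^m$ be a martingale of probability measures on $\R$ for a finite filtration $(\mathscr F_l)$, with $\mathscr F_0$ trivial. Let $N$ be a finitely valued real random variable, and let $W$ be independent of $(N,\mathscr F_m)$. If
\[
 1+\Inf(N;N+W)+\cS(\mu_0,W)-\E\,\cS(\mu_m,W)\le\varepsilon m,
\]
then $\frac1m\sum_{l<m}\E|\hat\mu_{l+1}(N)-\hat\mu_l(N)|^2\lesssim\varepsilon^{1/4}$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon\le1$. Let $Q:=N+W$ and
\[
 d_l:=\E\|\sigma(\mu_{l+1},W)-\sigma(\mu_l,W)\|_1+\E\|\operatorname{law}(Q|\mathscr F_{l+1})-\operatorname{law}(Q|\mathscr F_l)\|_1.
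\]
Pinsker's inequality, Lemma~\ref{lem:S}(1) and $\Inf(Q;\mathscr F_m)\le\Inf(Q;N)$ give $\frac1m\sum d_l\lesssim\varepsilon^{1/2}$. Consider the martingale of kernels
\[
 \Gamma_l(y,y'):=\E[e(N(y-y'))\,|\,\mathscr F_l,Q],\qquad b_l:=\E\|\Gamma_l\|^2_{L^2(\mu_l\otimes\mu_l)}\in[0,1].
\]
Given $(\mathscr F_{l+1},Q)$, draw $N_1,N_2$ independently, each from $\operatorname{law}(N|\mathscr F_l,Q)$ or from $\operatorname{law}(N|\mathscr F_{l+1},Q)$. Given $\mathscr F_{l+1}$, the variable $Q-N_i$ has the law of $W$ in the second case. In the first case its law differs from that of $W$ by at most the second norm in the definition of $d_l$. Since $N_1-N_2=(Q-N_2)-(Q-N_1)$, Lemma~\ref{lem:S}(3) gives
\[
 \E|\hat\mu_{l+1}-\hat\mu_l|(N_1-N_2)\lesssim d_l.
\]
The inner product of two of the kernels $\Gamma_l,\Gamma_{l+1}$ in $L^2(\alpha\otimes\alpha')$ is the conditional mean of $\hat\alpha\overline{\hat\alpha'}(N_1-N_2)$. In the expectation of such a product we may therefore exchange $\mu_l$ and $\mu_{l+1}$ at the cost $O(d_l)$. Martingale orthogonality in $L^2(\mu_l\otimes\mu_l)$ now yields
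\[
 g_l^2:=\E\|\Gamma_{l+1}-\Gamma_l\|_{L^2(\mu_{l+1}\otimes\mu_l)}^2+\E\|\Gamma_{l+1}-\Gamma_l\|_{L^2(\mu_l\otimes\mu_l)}^2\le2(b_{l+1}-b_l)+Cd_l.
\]
Thus $\frac1m\sum g_l\lesssim\varepsilon^{1/4}$. With $z_l:=\hat\mu_l(N)$, we have
\[
 \E(z_{l+1}-z_l)\bar z_l=\E\iint\Gamma_{l+1}\ud(\mu_{l+1}-\mu_l)\ud\mu_l=O(g_l+d_l).
\]
Indeed, replacing $\Gamma_{l+1}$ by $\Gamma_l$ costs $O(g_l)$. Drawing $Q$ from its law given $\mathscr F_l$ instead of $\mathscr F_{l+1}$ then costs $O(d_l)$, and what remains vanishes by the martingale property. Finally, sum the identity $|z_{l+1}-z_l|^2=|z_{l+1}|^2-|z_l|^2-2\operatorname{Re}(z_{l+1}-z_l)\bar z_l$.
\end{proof}

\section{The entropy of a large spectrum}\label{sec:duality}

The following lemma is an entropic relative of the approximate duality conjecture of Ben-Sasson and Ron-Zewi \cite{BZ}, for which polynomial bounds over $\mathbb F_2^n$ are obtained in \cite{LEE}. We need it in general finite groups. The proof begins with a de Finetti type argument, which also occurs in \cite{OAI}.

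\begin{lemma}\label{lem:AD}
Let $G$ be a finite abelian group, $D\ge\max(1,\log|G|)$, and $0<\eta\le\frac12$. Let $\mu,\nu$ be probability measures on $G,\hat G$, with $|\hat\mu|\ge\eta$ on the support of $\nu$. Then there are probability measures $\mu'\le\eta^{-C_0}\mu$ and $\nu'$ such that
\[
 \Div(\nu'\|\nu)+\cS(\mu',\nu')\lesssim D^{4/5}\log^2(1/\eta).
\]
Here $C_0\ge1$ and the implied constant are absolute.
\end{lemma}

\begin{proof}
Put $\ell:=\log(1/\eta)$, $r:=\lceil D^{2/5}\rceil$, $\kappa:=r^{-1/2}$ and $u:=2r\lceil C_1r\ell\rceil$, with $C_1$ large. Let $F(z):=\int e_z\,\hat\mu^{-u}\ud\nu$ and $B:=\{|F|\ge\frac12\}$. For independent $Y_i\sim\mu$ we have $\E F(Y_1+\dots+Y_u)=1$, while $|F|\le\eta^{-u}$. So the sum lies in $B$ with probability at least $\eta^u/2$.

Condition on this event. The variables are then exchangeable, so the numbers
\[
 d_i:=\E\,\Div\big(\operatorname{law}(Y_{i+1}|Y_1,\dots,Y_i)\,\|\,\mu\big),\qquad0\le i<u,
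\]
are nondecreasing. Their sum is at most $2u\ell$. Hence $d_i\le4\ell$ for $i\le u/2$, and $d_{i+r}-d_i\le4/(C_1r)$ for some $i\le u/2-r$. Let $\mu_0$ be the law of $Y_{i+1}$ given $Y_1,\dots,Y_i$. By the chain rule and Markov's inequality, we can fix the values of $Y_1,\dots,Y_i$ so that
\begin{gather*}
 \Div(\mu_0\|\mu)\le16\ell,\qquad\Div(Y_{i+1},\dots,Y_{i+r}\|\mu_0^{\otimes r})\le16/C_1,\\
 \Div(Y_{i+1},\dots,Y_u\|\mu_0^{\otimes r}\otimes\mu^{\otimes(u-i-r)})\le8u\ell.
\end{gather*}

Let $\omega:=\mu_0^{*r}$ and $\omega^+:=\mu_0^{*(r+1)}$. The entropy of convolution powers is concave in the exponent \cite{KV}. So for $(z,y)\sim\omega\otimes\mu_0$, the variable $\log(\omega(z)/\omega^+(z+y))$ has mean at most $D/r$. Its negative part has mean at most one. Call $(z,y)$ bad if this variable exceeds $\Lambda:=2(D/r+1)/\kappa$, and let
\[
 Z:=\{z:\mu_0\{y:(z,y)\text{ is bad}\}\le\kappa\}.
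\]
Then $\omega(Z)\ge\frac12$. By Pinsker's inequality, the event that $Y_{i+1}+\dots+Y_{i+r}\in Z$ and $Y_1+\dots+Y_u\in B$ has probability at least $\frac14$. By the third entropy bound, its probability under the product measure is at least $e^{-Cu\ell}$. Thus $\omega(Z\cap(B-z_0))\ge e^{-Cu\ell}$ for some $z_0$.

Define $A:L^2(Z,\omega)\to L^2(\nu)$ by $Ab:=\int_Zb(z)e_z\ud\omega(z)$. Its transpose maps $e_{z_0}\hat\mu^{-u}$ to $F(\cdot+z_0)$, so $\tau:=\|A\|\ge e^{-Cu\ell}$. Take a unit vector $b$ such that $v:=Ab$ has norm $\tau$, and let $\nu':=\tau^{-2}|v|^2\nu$. Since $|v|\le1$, we have $\Div(\nu'\|\nu)\lesssim u\ell$.

Let $b_y$ be the restriction of $b$ to those $z$ for which $(z,y)$ is not bad. By the definition of $Z$,
\[
 \int\|e_yv-e_yAb_y\|^2\ud\mu_0(y)\le\kappa\tau^2.
\]
Let $A^+:L^2(\omega^+)\to L^2(\nu)$ be defined like $A$. Then $e_yAb_y=A^+c_y$, where $c_y(z+y)=b_y(z)\omega(z)/\omega^+(z+y)$ satisfies $\|c_y\|^2\le e^\Lambda$. The operator $A^+$ has Hilbert--Schmidt norm one. Hence the projection $\Pi$ onto its left singular vectors with squared singular value at least $\kappa\tau^2e^{-\Lambda}$ has rank at most $e^\Lambda/(\kappa\tau^2)$, and
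\[
 \int\|(1-\Pi)e_yv\|^2\ud\mu_0(y)\le4\kappa\tau^2.
\]
Now $\cS(\mu_0,\nu')$ is the entropy of the mixture of the unit vectors $e_yv/\tau$. Deleting its off-diagonal blocks with respect to $\Pi$ can only increase the entropy, so
\[
 \cS(\mu_0,\nu')\le\log2+\log\operatorname{rank}\Pi+4\kappa D\lesssim D^{4/5}\ell^2.
\]
Finally, let $\mu'$ be $\mu_0$ conditioned on $\{\mathrm d\mu_0/\mathrm d\mu\le e^{32\ell+2}\}$, a set of $\mu_0$-measure at least $\frac12$. Then $\cS(\mu',\nu')\le2\cS(\mu_0,\nu')$ by Lemma~\ref{lem:S}(1).
\end{proof}

\section{The jumps of a positive function: a fixed number of steps}\label{sec:steps}

In this section and the next, $(\rho,\tree)$ is as in Proposition~\ref{prop:scalar}. For a node $I$, let $\mu_I$ be the probability measure $1_I\rho\ud y/|I|$, so that $\hat\mu_I=\hat\rho_I$.

Let $d:=\lfloor KL\rfloor$. Suppose that some real numbers, called \emph{generators}, are attached to the nodes, with at most $d$ on each chain. Along a chain they are numbered $\xi_1,\xi_2,\dots$ in order of appearance. A vector $n\in\{-1,0,1\}^d$ is \emph{available} at $I$ if its nonzero coordinates refer only to generators attached to $I$ or its ancestors. It then determines the frequency $\xi(n):=\sum n_i\xi_i$ on $I$.

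Let $M:=\lceil K^5\rceil$ and $G:=(\Z/M\Z)^d$, so that $\log|G|\le KL^3$. We regard $n$ as an element of $\hat G$. Define $Y(y)\in G$ by $Y_i(y):=\lfloor M\xi_iy\rfloor$, using the generators on the chain of $y$ and zero for any missing ones. If $n$ is available at $I$, then
\begin{equation}\label{eq:lift}
 |e(\xi(n)y)-e(n\cdot Y(y)/M)|\le K^{-3},\qquad y\in I.
\end{equation}
A tilde over a measure denotes its image under $Y$.

\begin{proposition}\label{prop:steps}
Let $T\ge K$, and let $\mathscr P_0,\dots,\mathscr P_T$ be successively finer partitions of the root into nodes, with $x\in I_k(x)\in\mathscr P_k$. For every measurable $N:[0,1)\to\{-1,0,1\}^d$,
\[
 \frac1T\sum_{k<T}\int_{\{N\text{ available at }I_k\}}\big|\hat\mu_{I_{k+1}}(\xi(N))-\hat\mu_{I_k}(\xi(N))\big|\ud x\lesssim L^{-1/32}.
\]
\end{proposition}

\begin{proof}
Set $\mathscr P_k:=\mathscr P_T$ for $k>T$. With $C_0$ from Lemma~\ref{lem:AD}, put
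\begin{gather*}
 t:=L^{1/4},\qquad s:=K^{1/10},\qquad p:=L^{-C_0},\qquad P:=L/p,\\
 j_0:=\lfloor L^{1/2}\rfloor,\qquad R_j:=K^{0.95}(PL^6)^{-j}.
\end{gather*}
Thus $R_j=K^{0.95-o(1)}$ for $1\le j\le j_0+1$.

\subsubsection*{The potentials}
A \emph{configuration} on a node $I$ consists of a label $a$ of $y\sim\mu_I$ and two masks for each value of $a$: a random element $W_a$ of $\hat G$, and a finitely valued real random variable $V_a$. Its $j$th value is
\[
 \E_a\Big[\Ent(W_a)-s\,\cS(\tilde\mu_{I,a},W_a)+L^3\big(\cS(\lambda_I,V_a)-t\,\cS(\mu_{I,a},V_a)\big)\Big]-R_j\Inf(a;y).
\]
Let $\Phi_j(I)$ be the supremum of these values. By Lemma~\ref{lem:unc}(1), the mean of the expression multiplying $L^3$ is at most $K+\Inf(a;y)+C$. Hence $0\le\Phi_j(I)\lesssim KL^3$.

For each $I$ and $1\le j\le j_0$, fix a configuration, with label $a_j$, whose value is within one of $\Phi_j(I)$. We arrange that each $V_{a_j}$ maximizes the expression multiplying $L^3$ up to an error of one. As the value is at least $-1$,
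\begin{equation}\label{eq:cheap}
 \Inf(a_j;y)+\E\,\cS(\tilde\mu_{I,a_j},W_{a_j})\le K^{0.9+o(1)}.
\end{equation}
Let $N_I$ have the law of $N(x)$ for $x$ uniform in $I$. For a value $a$ of $a_j$, define
\[
 c_a(n):=\Div(W_a+n\,\|\,W_a+N_I),\qquad\cG_j(a):=\{n:c_a(n)\le PR_j\}.
\]

\subsubsection*{The choice of $j$}
Choose $k$ uniformly in $\{0,\dots,T-1\}$ and $x$ uniformly in $[0,1)$. Write $I:=I_k(x)$, $I^h:=I_{k+h}(x)$ and $N:=N(x)$. Let $\Prob_h$ be the law obtained by then drawing $y$ from $\mu_{I^h}$, and producing from $y$, independently, the labels $a_1,\dots,a_{j_0}$ fixed for $I$. The events below are disjoint for different $j$, so we can fix $j$ with
\begin{equation}\label{eq:pigeon}
 \Prob_0\Big(N\in\cG_j(a_j)\setminus\bigcup_{i>j}\cG_i(a_i)\Big)\le\frac1{j_0}.
\end{equation}
Write $a:=a_j$, $b:=(a_i)_{i>j}$, $R:=R_j$ and $m:=\lfloor RL^{-5}\rfloor$. Call $n$ \emph{good} for $(I,a)$ if, given $I$ and $a$, the probability over $b$ that $n\notin\bigcup_{i>j}\cG_i(a_i)$ is at most $1/(4t)$. Under $\Prob_0$, the labels are independent of $N$ given $I$. Therefore
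\begin{equation}\label{eq:notgood}
 \Prob_0\big(N\in\cG_j(a),\ N\text{ is not good}\big)\le4t/j_0\lesssim L^{-1/4}.
\end{equation}

\subsubsection*{Little changes in $m$ steps}
Let $0\le h\le m$ and work under $\Prob_h$, at first given $(k,I)$. The kernel and masks fixed for $I$ also form a configuration on $I^h$. Let $\operatorname{gap}_h\ge0$ be the amount by which its value falls short of $\Phi_j(I^h)$, and put
\[
 \chi_h:=\E\big[\cS(\mu_{I,a},V_a)-\cS(\mu_{I^h,a},V_a)\big]\ge0.
\]
We compare the mean value on $I^h$ with the value on $I$. The terms with $W_a$ do not decrease, by Lemma~\ref{lem:S}(1). The information $\Inf(a;y)$ decreases by $\Inf(a;I^h)$. The expression multiplying $L^3$ is $\Delta_I-(t-1)\cS$, and the mean of $\Delta$ decreases by at most $\Inf(a;I^h)+C$, by Lemma~\ref{lem:unc}(2). Thus
\[
 \E\operatorname{gap}_h+L^3(t-1)\chi_h+(R-L^3)\Inf(a;I^h)\le\E\,\Phi_j(I^h)-\Phi_j(I)+CL^3.
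\]
On averaging over $(k,I)$, the right side telescopes to $O(mKL^3/T+L^3)=O(mL^3)$. Hence, on average,
\begin{equation}\label{eq:static}
 \operatorname{gap}_h\lesssim R,\qquad\chi_m\lesssim m/t,\qquad\Inf(a;I^m)\lesssim L^{-2},\qquad\Div(N_{I^h}\|N_I)\lesssim R.
\end{equation}
The last bound comes from the same telescoping for $\Ent(N_I)\le KL^3$. Let $\pi_h$ be the law of $a$ when $y\sim\mu_{I^h}$. By Pinsker's inequality,
\begin{equation}\label{eq:TV}
 \E\|\pi_h-\pi_m\|_1\lesssim1/L.
\end{equation}
In particular, the laws of $(k,x,a)$ under $\Prob_0,\dots,\Prob_m$ differ by $O(1/L)$.

\subsubsection*{Large coefficients come from $\cG_j(a)$}
Given $(I,I^h,a)$, let $\Sigma\subseteq\hat G$ be the set where the Fourier transform of $\tilde\mu_{I^h,a}$ has modulus at least $1/L$. Let $\operatorname{cap}$ be the maximum of
\[
 \Ent(W_a+N')-\Ent(W_a)=\Inf(N';N'+W_a)
\]
over random elements $N'$ of $\Sigma$, and let $N'\sim\nu$ attain it. The Lagrange condition says that $\Div(W_a+n\|W_a+N')=\operatorname{cap}$ on the support of $\nu$. Lemma~\ref{lem:AD} provides $\mu'\le\tilde\mu_{I^h,a}/p$ and $N''\sim\nu'$ with $\Div(\nu'\|\nu)+\cS(\mu',N'')\le B$, where $B=K^{0.8+o(1)}$. Then
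\[
 \Ent(W_a+N'')-\Ent(W_a)=\operatorname{cap}-\Div(W_a+N''\|W_a+N')\ge\operatorname{cap}-B.
\]
Now refine the label on $I^h$ by splitting each class $a$ in two, so that one part has relative mass $p$ and $Y\sim\mu'$ on it. On that part replace $W_a$ by $W_a+N''$, and keep all other masks. By Lemma~\ref{lem:S}, the value increases by at least $p(\E_a\operatorname{cap}-B-sB)-R\log2$. This cannot exceed $\operatorname{gap}_h$. So $\E\operatorname{cap}\lesssim R/p$ under $\Prob_h$.

Let $N_\Sigma$ be $N_{I^h}$ conditioned on $\Sigma$. Then $\E\,c_a(N_\Sigma)\le\operatorname{cap}+\Div(N_\Sigma\|N_I)$, while
\[
 \Prob(N_{I^h}\in\Sigma)\,\Div(N_\Sigma\|N_I)\le\Div(N_{I^h}\|N_I)+\log2.
\]
Hence $1_\Sigma(N)c_a(N)$ has mean $O(R/p)$ under $\Prob_h$. Markov's inequality and \eqref{eq:TV} give, for each $h\le m$,
\begin{equation}\label{eq:gate}
 \Prob_m\big(N\in\Sigma\setminus\cG_j(a)\big)\lesssim1/L.
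\end{equation}

\subsubsection*{Good frequencies are masked}
Fix $(k,I,a)$, and give $N$ its conditional law under $\Prob_m$. Let $\zeta(n):=\xi(n)$ if $n$ is good and available at $I$, and $\zeta(n):=0$ otherwise. Put $Z:=\zeta(N)$, $V:=V_a+\theta_I$ and
\[
 \kappa(n):=\Div(V+\zeta(n)\,\|\,V+Z),\qquad\iota:=\E\,\kappa(N)=\Inf(Z;Z+V)<\infty.
\]
We compare $V_a$ with its competitor $V_a+Z$. By Lemmas~\ref{lem:unc}(3,4) and~\ref{lem:S},
\begin{equation}\label{eq:iota}
\begin{split}
 \iota&\le1+t\big[\cS(\mu_{I,a},V_a+Z)-\cS(\mu_{I,a},V_a)\big]\\
 &\le Ct+t\,\Inf(b;y|a)+t\,\E_b\big[\cS(\mu_{I,a,b},V+Z)-\cS(\mu_{I,a,b},V)\big].
\end{split}
\end{equation}
For fixed $b$, sort the vectors $n$ into types. Type $0$ means $\zeta(n)=0$. Any other $n$ has as its type the least $i>j$ with $n\in\cG_i(a_i)$, or type $*$ if there is none. By Lemma~\ref{lem:S}(1), the last bracket is at most $\log(j_0+2)$ plus its average after conditioning $N$ on the type.

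Type $0$ contributes nothing. By Lemma~\ref{lem:S}(2), type $*$ contributes at most $\E[\kappa(N);N\text{ has type }*]$. The mean of this over $b$ is at most $\iota/(4t)$, by goodness. If $N_i$ is $N$ conditioned on type $i$, then Lemma~\ref{lem:S}(2), \eqref{eq:lift} and Fannes's inequality bound the bracket by
\[
 \cS(\mu_{I,a,b},\xi(N_i))\le\cS(\tilde\mu_{I,a,b},N_i)+2\le\cS(\tilde\mu_{I,a,b},W_{a_i})+PR_i+2.
\]
Here we used $\Inf(N_i;N_i+W_{a_i})\le\E\,c_{a_i}(N_i)\le PR_i$. After averaging over $a$ and $b$, the first term on the right and $\Inf(b;y|a)\le\sum_i\Inf(a_i;y)$ are at most $K^{0.9+o(1)}$, by \eqref{eq:cheap} and Lemma~\ref{lem:S}(1). Absorbing $\iota/4$ in \eqref{eq:iota}, we obtain
\begin{equation}\label{eq:masked}
 \E\,\iota\lesssim tPR_{j+1}\lesssim m/t.
\end{equation}

\subsubsection*{Conclusion}
Under $\Prob_m$ and given $(k,I,a)$, the measures $\mu_{I^h,a}$ form a martingale. We apply Lemma~\ref{lem:mask} with frequency $Z$ and mask $V$. Passing from $V_a$ to $V$ increases $\chi_m$ by at most $C$, by Lemmas~\ref{lem:S}(2) and~\ref{lem:unc}(4). So \eqref{eq:static}, \eqref{eq:masked} and Jensen's inequality give
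\[
 \frac1m\sum_{h<m}\E\big|\hat\mu_{I^{h+1},a}(Z)-\hat\mu_{I^h,a}(Z)\big|\lesssim t^{-1/8}=L^{-1/32}.
\]
Suppose that $N$ is available at $I$ but not good. By \eqref{eq:notgood}, \eqref{eq:TV}, \eqref{eq:gate} and \eqref{eq:lift}, both $\hat\mu_{I^h,a}(\xi(N))$ and $\hat\mu_{I^{h+1},a}(\xi(N))$ are then $O(1/L)$, outside an event of probability $O(L^{-1/4})$. Since $\mu_{I^h}=\sum_a\pi_h(a)\mu_{I^h,a}$, one more use of \eqref{eq:TV} gives
\[
 \frac1m\sum_{h<m}\E\Big[\big|\hat\mu_{I^{h+1}}(\xi(N))-\hat\mu_{I^h}(\xi(N))\big|;\ N\text{ available at }I\Big]\lesssim L^{-1/32}.
\]
This differs from the required average by $O(m/T)=O(K^{-0.05})$.
\end{proof}

\section{The jumps of a positive function: general trees}\label{sec:scalar}

We prove Proposition~\ref{prop:scalar}, with $\delta=L^{-1/500}$. The task is to find generators and partitions that capture most jumps in $K\delta^{-O(1)}$ steps. A bound of $KL$ steps would not be enough.

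\subsubsection*{The generators}
We adapt the Riesz product proof of Chang's lemma \cite{Chang}. Let $\eta\in(\delta/32,\delta/16]$ be a power of two. Call a node $I$ \emph{thick} if its two end intervals of length $\eta|I|$ are nodes. Any other node contains a leaf longer than $\eta|I|$, so a chain has on average $O(1/\delta)$ nodes that are not thick. Let $r:=\lceil K^2\rceil$. Take smooth $0\le\phi_I\le1_I$, equal to one between the end intervals, with $|\phi_I^{(k)}|\le(Cr/(\eta|I|))^k$ for $k\le r$.

Go down the tree. At a thick node $I$, attach a new generator $\xi$ as long as the following is possible: fewer than $d$ generators have been attached at or above $I$, the number $\xi$ is farther than $K^5/|I|$ from all their $\{-1,0,1\}$-combinations, and $|\hat\mu_I(\xi)|>\delta/2$. For such $\xi$, choose $|c|=1$ so that $u:=\phi_I\operatorname{Re}(ce_\xi)$ has $\int u\ud\mu_I\ge\delta/4$. Then $\int\log(1+\delta u/8)\ud\mu_I\ge\delta^2/64$.

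Let $\Pi$ be the product of the factors $1+\delta u/8$ over all generators. Including a new factor changes $\int\Pi$ by at most $3^d$ integrals, each of a product of at most $d$ cutoffs against a frequency larger than $K^5/|I|$. The $r$th derivative of such a product is at most $(K^4/|I|)^r$. Integration by parts bounds the change by $3^dK^{-r}|I|$, so $\int_0^1\Pi\le2$. By Jensen's inequality, $\int\rho\log\Pi\le K+\log2$. Hence a chain carries $O(K\delta^{-2})$ generators on average, and the bound $d$ is reached only on a set of measure $o(1)$.

Outside this set, take any $\xi$, and let $I$ be the first thick node of the chain with $|\hat\mu_I(\xi)|>\delta/2$, if there is one. Every earlier $\delta$-jump has an endpoint that is not thick. Also $|\xi-\xi(n)|\le K^5/|I|$ for some $n$ available at $I$. After $10L$ more levels, the coefficients at $\xi$ and $\xi(n)$ agree up to a fixed phase and an error $O(1/K)$. Let $\cJ(x)$ be the maximum over $n$ of the number of $\delta/2$-jumps of $\hat\mu_I(\xi(n))$ along the part of the chain where $n$ is available, and let $N(x)$ be a maximizer. It remains to estimate $\cJ$.

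\subsubsection*{Registration}
Go down the tree again. A point $x\in I$ is \emph{pending} at $I$ if it has not been registered above $I$, the vector $N(x)$ is available at $I$, and $|\hat\mu_I(\xi(N(x)))|>\delta/8$. If the pending points have measure at least $K^{-1/2}|I|$, we \emph{register} them and call $I$ a \emph{batch}. A chain contains at most $K^{1/2}$ batches on average.

Few jumps precede registration. To see this, mark the root, the nodes carrying generators, and each node where $\tilde\mu_I$ is farther than $\delta/16$ in $\ell^1$ from its value at the previous marked node. Since $\Ent(Y)\le KL^3$, Pinsker's inequality shows that a chain has at most $KL^4$ marked nodes on average. From one marked node until just before the next, the coefficients at available frequencies stay within $\delta/8$ of their initial values, by \eqref{eq:lift}. So a $\delta/2$-jump has its endpoints in different such stretches. One endpoint has modulus above $\delta/4$. If the jump precedes registration, then $x$ is pending at the start of that endpoint's stretch, and this node is not a batch. Each stretch serves at most two jumps. Hence the mean number of these jumps is $O(K^{1/2}L^4)$.

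\subsubsection*{A mask for the registered frequencies}
We build a finitely valued real mask $W$ along each chain, starting from $W=0$. Let $\epsilon$ denote a fresh uniform element of $\{0,1\}$. At a batch $I$, replace $W$ by $W+\epsilon\xi$ as long as there is a $\xi$ with
\begin{equation}\label{eq:rule}
 |\hat\mu_I(\xi)|>\delta/8,\qquad\Inf(\epsilon;\epsilon\xi+W+\theta_I)\ge\log2-\delta^2/256.
\end{equation}
Suppose that this is done $r_I$ times. The informations in \eqref{eq:rule} are increments of the differential entropy of $W+\theta_I$. So Lemma~\ref{lem:unc}(3) shows that $\cS(\lambda_I,W)$ grows by at least $r_I(\log2-\delta^2/256)$. The state $\sigma(\mu_I,\epsilon\xi)$ has eigenvalues $\frac12(1\pm|\hat\mu_I(\xi)|)$, so $\cS(\mu_I,W)$ grows by at most $r_I(\log2-\delta^2/128)$. Thus $\Delta_I(\mu_I,W)$ grows by at least $r_I\delta^2/256$.

By Lemma~\ref{lem:unc}(1,2), this quantity never exceeds $K+C$, and its mean decreases by at most $C$ from a batch to the next batches or leaves. So the procedure terminates, and $\sum r_I$ along a chain has mean $O(K\delta^{-2})$.

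When the procedure ends at $I$, the second condition in \eqref{eq:rule} fails for every frequency $\xi$ registered there. Then $\Ent(\epsilon|\epsilon\xi+W+\theta_I)>\delta^2/256$. By Fano's inequality, the densities of $W+\theta_I$ and $\xi+W+\theta_I$ have a common part of mass at least $c\delta^3$. So two copies of $W+\theta_I$ can be coupled to differ by exactly $\xi$ with probability at least $c\delta^3$. This property survives the addition of independent summands. Let $W^*$ be the current $W$ plus the variables $\theta_I$ of all batches so far. By Lemma~\ref{lem:S}(3),
\begin{equation}\label{eq:control}
 |\hat\mu(\xi)-\hat\mu'(\xi)|\lesssim\delta^{-3}\|\sigma(\mu,W^*)-\sigma(\mu',W^*)\|_1
\end{equation}
for all $\mu,\mu'$ and all frequencies $\xi$ registered so far.

\subsubsection*{The partitions}
Stop at the root, at all batches, and whenever $\sigma(\mu_I,W^*)$ is farther than $c'\delta^4$ in trace norm from its value at the previous stop. At a batch, $\cS(\mu_I,W^*)$ grows by at most $r_I+C$. Between stops, its mean decreases by the mean relative entropy, as in Lemma~\ref{lem:S}(1). By Pinsker's inequality, a chain has $O(K\delta^{-10})$ stops on average. So it has at most $T:=\lceil K\delta^{-11}\rceil$ stops outside a set of measure $O(\delta)$.

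Let $\mathscr P_k$ consist of the stops of generation $k$ and the leaves that they do not cover. For small $c'$, \eqref{eq:control} shows that a registered coefficient stays within $\delta/8$ of its value at the last stop. Each $\delta/2$-jump after registration therefore adds at least $\delta/4$ to the variation of the coefficient along the stops. By Proposition~\ref{prop:steps}, the number of these jumps has integral
\[
 O(\delta^{-1}TL^{-1/32})=O(K\delta^{-12}L^{-1/32})=o(\delta K)
\]
outside the exceptional sets, since $13/500<1/32$.

Altogether, $\cJ_\delta\rho$ has integral $o(\delta K)$ outside a set of measure $o(1)$. Proposition~\ref{prop:scalar} now follows from Lemma~\ref{lem:restart}.\qed

\section{The jumps of a vector-valued function}\label{sec:vector}

We pass to vector-valued functions by an energy increment argument, in the manner of the weak regularity lemma \cite{FK}.

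\begin{proof}[Proof of Proposition~\ref{prop:vector}]
Put $\varepsilon:=\delta/12$. Add to $|f|$ a constant on each leaf, to obtain $\rho\le2e^K$ with average one on all nodes. Write $f=v\rho$ with $|v|\le1$, and define $\mu_I$ as before.

A \emph{stage} is a node $J$ with a finite measurable partition $\mathscr A$ of $J$. We start with the root and the trivial partition. At a stage, let $\bar v=\sum_{a\in\mathscr A}v_a1_a$ be the conditional expectation of $v$ for $\mu_J$. Call a node $I\subseteq J$ bad if
\[
 \text{(i)}\quad\Big|\int(v-\bar v)e_\xi\ud\mu_I\Big|>\varepsilon\ \text{ for some }\xi,\qquad\text{or}\qquad\text{(ii)}\quad\sum_{a\in\mathscr A}|\mu_I(a)-\mu_J(a)|>\varepsilon.
\]
Each maximal bad node $I$, possibly $J$ itself, begins a new stage with the restriction of $\mathscr A$. In case (i), we also refine this partition by $O(1/\varepsilon)$ sets on which $e_\xi$ is constant up to $\varepsilon/4$.

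In case (i), the new conditional expectation differs from $\bar v$ by at least $\varepsilon/2$ in $L^1(\mu_I;X)$. These differences are increments of one martingale bounded by one. By martingale cotype, a chain has on average $O(\varepsilon^{-q})$ stages of type (i). Each of them adds $O(\log(1/\varepsilon))$ to the entropy of the partition. Passing to subintervals reduces the mean entropy by the mean relative entropy, and the relative entropy is at least $\varepsilon^2/2$ in case (ii). Hence a chain has on average $O(\varepsilon^{-q-3})$ stages in all. It has at most $m_0=C\varepsilon^{-q-3}$ stages outside a set of measure $\frac14$. In the first $m_0$ stages, $\#\mathscr A\le(C/\varepsilon)^{m_0}\le K$.

Fix one of these stages with $J$ not bad, and let $\mathscr R$ consist of the nodes in $J$ that are not contained in a bad one. Together with the siblings of its elements other than $J$, it forms a tree with root $J$. On this tree the sum in (ii) is at most $3\varepsilon$. For $p_a:=\mu_J(a)>0$, define on each of its leaves $I$
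\[
 \rho_a:=\begin{cases}1_a\rho/\mu_I(a),&\mu_I(a)\ge p_a,\\(1_a\rho+p_a-\mu_I(a))/p_a,&\mu_I(a)<p_a.\end{cases}
\]
Then $\ave{\rho_a}_I=1$ and $\ave{|1_a\rho-p_a\rho_a|}_I=|\mu_I(a)-p_a|$. If $p_a\ge K^{-2}$, then $\rho_a\le e^{2K}$, and the other classes have total mass at most $1/K$. Therefore, for all $I\in\mathscr R$ and all $\xi$,
\[
 \Big|\hat f_I(\xi)-\sum_{p_a\ge K^{-2}}p_av_a\ave{\rho_ae_\xi}_I\Big|\le5\varepsilon.
\]
So a $\delta$-jump of $f$ within $\mathscr R$ is an $\varepsilon$-jump of $\rho_a$ for classes of total mass at least $\varepsilon/2$. The number of such jumps is thus at most $2\varepsilon^{-1}\sum_{p_a\ge K^{-2}}p_a\cJ_\varepsilon\rho_a$. By Proposition~\ref{prop:scalar}, its average on $J$ is $O(\varepsilon^{-1}L^{-1/500}K)$.

The first $m_0$ stages therefore contribute on average $O(\varepsilon^{-q-4}L^{-1/500}K)=O(\delta K)$ jumps, including those between different stages. Lemma~\ref{lem:restart} completes the proof.
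\end{proof}

\section{The maximal estimate}\label{sec:final}

Let $X$ be a UMD space. Fix a Schwartz function $\varphi$ with $\hat\varphi$ supported in $[-\frac1{20},\frac1{20}]$ and $\varphi\ge1$ on $[-\frac12,\frac12]$, and put
\[
 f(I,\xi):=\frac1{|I|}\int f(y)e_\xi(y)\varphi\Big(\frac{y-c_I}{|I|}\Big)\ud y.
\]
Up to a constant, $|f(I,\xi)|$ is at most the size of the unit tile $(I,-2\pi\xi)$ in the sense of \cite[Section 2.2]{DP}. So the following is a special case of \cite[Theorem B]{DP}.

\begin{theorem}[Di Plinio]\label{thm:DP}
There is $r=r(X)<\infty$ with the following property. Let $|f|\le1_F$, and let $\mathscr U$ be a finite set of pairs $(I,\xi)$, with $I$ dyadic and $|f(I,\xi)|\ge\lambda$. Suppose that distinct pairs with $|I'|\le|I|$ and $I'\cap3I\ne\varnothing$ satisfy $|\xi-\xi'|>2/|I'|$. Then $\sum_{\mathscr U}|I|\lesssim\lambda^{-r}|F|$.
\end{theorem}

Let $I_\pm$ be the halves of $I$, and put $h_I:=1_{I_-}-1_{I_+}$ and $k_I:=h_{I_-}-h_{I_+}$. Our model operator is the maximally modulated shift of Petermichl \cite{Pet},
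\[
 C_\tree f:=\sup_\xi\Big|\sum_{I\in\tree\text{ not a leaf}}d_I(\xi)k_I\Big|,\qquad d_I(\xi):=\ave{fe_\xi h_I}_I.
\]
Note that $|d_I(\xi)|=|\hat f_{I_\pm}(\xi)-\hat f_I(\xi)|$.

\begin{proposition}[Tree lemma]\label{prop:tree}
If $(f,\tree)$ has height $K$, then $\|C_\tree f\|_2\lesssim KL^{-\beta}$.
\end{proposition}

\begin{proof}
Let $\delta=L^{-\beta}$, let $\sigma$ range over $\{2^{-i}\delta:i\ge0\}$, and put $B_\sigma:=Ce^K/\sigma$.

\subsubsection*{A list of frequencies}
Suppose that $I'\in\tree$ and $|\hat f_{I'}(\xi')|>\sigma$. The function $1_{[-1/2,1/2)}/\varphi$ has bounded variation. So it is within $O(1/B_\sigma)$ in $L^1$ of a function whose Fourier transform is $O(1)$ and supported in $[-B_\sigma,B_\sigma]$. It follows that $|f(I',\xi'')|\ge B_\sigma^{-2}$ for some $\xi''$ with $|\xi''-\xi'|\le B_\sigma/|I'|$.

Select pairs with $I\in\tree$ and $|f(I,\xi)|\ge B_\sigma^{-2}$ greedily, by decreasing length, subject to the separation in Theorem~\ref{thm:DP}. Then replace each selected $I$ by those thirds of $3I$ that are nodes. We obtain a family $\mathscr U_\sigma$ with $\sum_{\mathscr U_\sigma}|I|\le B_\sigma^C$ such that
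\begin{equation}\label{eq:list}
 |\hat f_{I'}(\xi')|>\sigma\quad\Longrightarrow\quad I'\subseteq I,\ |\xi-\xi'|\le2B_\sigma/|I'|\ \text{ for some }(I,\xi)\in\mathscr U_\sigma.
\end{equation}

\subsubsection*{One frequency}
For $(I,\xi)\in\mathscr U_\sigma$, divide the nodes in $I$ into \emph{regions}. A new region starts whenever the coefficient at $\xi$ differs by more than $10\sigma$ from its value at the top of the current one. By martingale cotype, the tops have total length $O(\sigma^{-q}|I|)$.

For a region with top $J$, consider its nodes $I'$ that have a child in the region. The sum of $d_{I'}(\xi)h_{I'}$ over them telescopes, and is bounded by $30\sigma$. Both $(h_{I'})$ and $(k_{I'})$ are martingale differences, and $|h_{I'}|=|k_{I'}|$. So UMD and randomization show that the corresponding sum of $d_{I'}(\xi)k_{I'}$ has dyadic BMO norm $O(\sigma)$. Let $U_J$ be the maximal function of its partial sums by levels. On each top of a following region, we replace $U_J$ by its supremum there, which adds $O(\sigma)$. By the John--Nirenberg inequality, $\ave{\exp(cU_J/\sigma)}_J\le e$.

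Let $J=J_1\supset J_2\supset\cdots$ be the successive tops containing $x$. The maximal inequality for positive supermartingales shows that $\sup_r\sum_{i\le r}(cU_{J_i}/\sigma-1)$ exceeds $\lambda$ on a subset of $J$ of measure at most $e^{-\lambda}|J|$. Let $Z_\sigma$ be the maximum of zero and all these suprema, over all tops $J$ and all pairs in $\mathscr U_\sigma$. Then $\|Z_\sigma\|_2\lesssim\log B_\sigma$. A sum of $d_{I'}(\xi)k_{I'}(x)$ over consecutive nodes of the chain that meet $r$ regions is
\begin{equation}\label{eq:regions}
 O\big(\sigma(Z_\sigma(x)+r)\big),\quad\text{apart from at most $r$ of its terms.}
\end{equation}

\subsubsection*{All frequencies}
Fix $x$ and $\xi'$, and let $z_0,z_1,\dots$ be the coefficients at $\xi'$ along the chain. The $k$th term of the model sum has norm $|z_{k+1}-z_k|$. Let $k_\sigma$ be the first index with $|z_k|>\sigma$, or $\infty$ if there is none. We split the sum into the block $k\ge k_\delta-1$ and the blocks $k_\sigma-1\le k<k_{2\sigma}-1$ for $\sigma<\delta$.

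The first $C\log B_\sigma$ terms of a block contribute $O(\sigma\log B_\sigma)$, plus $2\cJ_\delta f(x)$ if $\sigma=\delta$. In the remaining terms we replace $\xi'$ by the frequency $\xi$ that \eqref{eq:list} provides at the index $k_\sigma$. Apart from the fixed phase $e((\xi'-\xi)x)$, this changes the coefficients by geometrically decreasing amounts with sum at most $\sigma/10$. If $\sigma<\delta$, the new coefficients have norm at most $3\sigma$, so the block meets at most two regions. If $\sigma=\delta$, it meets at most $\cJ_\delta f(x)+2$ regions. By \eqref{eq:regions},
\[
 C_\tree f\lesssim1+\cJ_\delta f+\sum_\sigma\sigma(Z_\sigma+\log B_\sigma).
\]
The right side has $L^2$ norm $O(\delta K)$, by Proposition~\ref{prop:vector}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:max}]
Consider a translated and dilated dyadic grid, restricted to finitely many consecutive scales, and let $Cg:=\sup_\xi|\sum_I\ave{ge_\xi h_I}_Ik_I|$ be its model operator. Sort the intervals into families $\mathscr S_i$, according to whether the largest average of $|g|$ over $I$ and its ancestors lies in $(2^i,2^{i+1}]$. The maximal intervals $J\in\mathscr S_i$ have total length at most $2^{-i}\|g\|_1$. The elements of $\mathscr S_i$ inside $J$, together with their children, form a tree on which the averages are at most $2^{i+2}$.

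Let $Mg$ be the Hardy--Littlewood maximal function of $|g|$. Only the families with $2^i<\lambda$ contribute where $Mg\le\lambda$. So Proposition~\ref{prop:tree}, applied to $2^{-i-2}g1_J$, gives
\begin{equation}\label{eq:good}
\begin{split}
 \|Cg\|_{L^2(\{Mg\le\lambda\})}&\lesssim\sum_{2^i<\lambda}2^i\psi_\beta(2^{-i}\|g\|_\infty)(2^{-i}\|g\|_1)^{1/2}\\
 &\lesssim\psi_\beta(\|g\|_\infty/\lambda)(\lambda\|g\|_1)^{1/2}.
\end{split}
\end{equation}

We now average over grids, as in \cite{Pet,Hyt}. Use the lengths $2^lr$, $|l|\le n$, translate uniformly over one largest length, and integrate over $r\in[1,2)$ against $\mathrm dr/r$. The averaged shift is the convolution with
\[
 \frac1u\int_{2^{-n-1}|u|}^{2^n|u|}w(v)\ud v,\qquad w(u):=\int k_{[0,1)}(v+u)h_{[0,1)}(v)\ud v.
\]
The function $w$ is odd, and $\int_0^\infty w=-\frac18$. So these kernels are $O(1/|u|)$ and tend to $-1/(8u)$ as $n\to\infty$. By dominated convergence in the definition of the partial Fourier integrals, $S^*g$ is at most a constant times the lower limit of the averages of $Cg$. Minkowski's inequality and Fatou's lemma then give \eqref{eq:good} with $S^*$ in place of $C$. Chebyshev's inequality and $|\{Mg>\lambda\}|\lesssim\|g\|_1/\lambda$ yield \eqref{eq:max}.
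\end{proof}

Together with Section~\ref{sec:around}, this proves Theorems~\ref{thm:main} and~\ref{thm:T}.

\end{document}
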